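\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\TRb}{\mathrm{TR}_{\mathrm{bd}}}
\DeclareMathOperator{\Aper}{Aper}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator*{\hocolim}{hocolim}

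\title{Aperiodic maps and topological restriction homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55M20, 55P42, 55P91, 55R70, 37C25}
\keywords{periodic points, topological restriction homology, Fuller trace, parametrized spectra, controlled topology}

\begin{document}

\begin{abstract}
We show that topological restriction homology describes the space of self-maps of a closed $m$-manifold that have no periodic points at all. This space has an $(m-3)$-connected map to the space of self-maps equipped with a bounded null-homotopy of the infinite Fuller trace. The range is sharp, and boundedness is automatic when the fundamental group is finite.

It follows that the class in $\TR$ constructed by Malkiewich and Ponto is the complete obstruction to removing all periodic points from a family of maps, when the fiber has finite fundamental group and dimension at least three more than the base. We also compute the low homotopy groups of the space of aperiodic self-maps of an odd sphere.
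\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a closed connected smooth manifold $M$ of dimension $m\geq 3$, a continuous map $f\colon M\to M$ is \textbf{aperiodic} if no iterate of $f$ has a fixed point. In this paper we determine the homotopy type of the space $\Aper(M)$ of all such maps in a range of degrees.

The basic invariants go back to Fuller \cite{Fu}. The fixed points of $f^N$ correspond to those of the self-map $(x_i)\mapsto (f(x_{i-1}))$ of $M^N$, which commutes with the cyclic group $C_N$. The equivariant Reidemeister trace of this self-map is the $N$th \textbf{Fuller trace}. It lies in the equivariant stable homotopy of the twisted loop space
\[
\Lambda_N(f)=\{\,(x_i,\gamma_i)_{i\in\Z/N}\ \mid\ \gamma_i\in M^I \text{ runs from } f(x_i)\text{ to }x_{i+1}\,\}.
\]
Answering questions of Klein and Williams \cite{KW2}, Malkiewich and Ponto proved that these traces recover the Reidemeister traces of the iterates and are compatible under restriction \cite[Theorem 1.1]{MP}. They therefore define the \textbf{infinite Fuller trace} $\theta(f)$, a class in $\pi_0$ of the twisted topological restriction homology
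\[
\TR(M;f)\simeq\prod_{N\geq 1}\Sigma^\infty_+\Lambda_N(f)_{hC_N}.
\]
This class is also the image of $f$ under a trace from the $K$-theory of endomorphisms \cite{CLMPZ}.

Together with Jezierski's theorem \cite{J1,J2}, this shows that if $\theta(f)=0$ then, for each $n$ separately, $f$ is homotopic to a map with no $n$-periodic points \cite[Corollary 1.4]{MP}. The homotopies for different $n$ need not converge, so one does not obtain an aperiodic map. The result also leaves open what the higher homotopy groups of $\TR$ say about aperiodic maps. Our main theorem addresses both points.

One refinement is needed. A homotopy from $f$ to an aperiodic map cancels the orbits of every period using paths from a single compact set. For compact $K\subseteq M^I$, let $\Lambda_N^K(f)\subseteq \Lambda_N(f)$ be the subspace on which every $\gamma_i$ lies in $K$. Let $J$ be a nonempty set of positive integers closed under taking divisors, and put
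\[
\TR^J(M;f)=\prod_{N\in J}\Sigma^\infty_+\Lambda_N(f)_{hC_N},\qquad
\TRb^J(M;f)=\hocolim_K\prod_{N\in J}\Sigma^\infty_+\Lambda^K_N(f)_{hC_N}.
\]
We call the second spectrum \textbf{bounded $\TR$}. The trace $\theta(f)$ lifts to it. Let $\cZ^J(M)$ be the space of pairs consisting of a map $f$ and a null-homotopy of $\theta(f)$ in $\TRb^J(M;f)$. Call $f$ \textbf{$J$-free} if $f^N$ has no fixed points for any $N\in J$, and let $\Free^J(M)$ be the space of such maps. A $J$-free map has a canonical null-homotopy of its trace. The case of most interest is $J=\mathbb N$, where $\Free^J(M)=\Aper(M)$.

\begin{thm}[Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}]\label{thm:main}
For every $J$, the map
\[ \Free^J(M)\longrightarrow \cZ^J(M) \]
is $(m-3)$-connected. If $\pi_1M$ is finite or $J$ is finite, then $\TRb^J(M;f)\to\TR^J(M;f)$ is an equivalence.
\end{thm}

So when $\pi_1M$ is finite, the homotopy fiber of $\Aper(M)\to\Map(M,M)$ over an aperiodic map $f$ has an $(m-3)$-connected map to $\Omega^{\infty+1}\TR(M;f)$. For spheres this gives an explicit answer.

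\begin{cor}\label{cor:spheres}
Let $m\geq5$ be odd. For $0\leq i\leq m-4$,
\[ \pi_i\Aper(S^m)\cong\prod_{N\geq 2}\pi^s_{i+1}\big((BC_N)_+\big). \]
In particular, the path components of $\Aper(S^m)$ are in bijection with $\prod_{N\geq2}(\Z/2\oplus\Z/N)$.
\end{cor}

Neither the range nor the boundedness condition in Theorem \ref{thm:main} can be improved in general.

\begin{prop}\label{prop:sharp}
For the torus $M=\T^m$ and any $J$, the map of Theorem \ref{thm:main} is not $(m-2)$-connected. If $J$ is infinite and $\TRb^J$ is replaced by $\TR^J$, it is not even surjective on components.
\end{prop}

\subsection*{Fiberwise invariants}
A family of maps over a base $B$ has a fiberwise trace, which is a section of the spectra above over $B$. Theorem \ref{thm:main} makes this section a complete obstruction.

\begin{thm}\label{thm:bundles}
Let $E\to B$ be a smooth bundle with fiber $M$ over a CW complex of dimension at most $m-3$. A map $f\colon E\to E$ over $B$ is fiberwise homotopic to a $J$-free map if and only if its fiberwise trace in $\TRb^J$ vanishes.
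\end{thm}

\begin{cor}\label{cor:finite}
If in addition $\pi_1M$ is finite, the following are equivalent.
\begin{enumerate}
\item $f$ is fiberwise homotopic to a map with no periodic points of any period.
\item For each $n$, $f$ is fiberwise homotopic to a map with no $n$-periodic points.
\item The fiberwise infinite Fuller trace of $f$ vanishes in $\TR$.
\end{enumerate}
\end{cor}

When $J$ is the set of divisors of $n$, Theorem \ref{thm:bundles} specializes to the statement of \cite[Conjecture 1.8]{MP}, whose case $n=1$ is due to Klein and Williams \cite{KW1}. Most of the work below is needed because $J$ is infinite. L.~Williams \cite{Wi} has shown that in families the Fuller trace is strictly stronger than the Reidemeister traces of the iterates.

The aperiodic maps we construct are uniform limits, and we make no claim that they are smooth. Proposition \ref{prop:sharp} concerns the connectivity in Theorem \ref{thm:main}. We do not know whether the equivalence of (1) and (2) persists for bases of larger dimension.

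\subsection*{Organization}
Section \ref{sec:transfer} describes the trace concretely. In Part \ref{part:squeeze} we make a bounded null-homotopy arbitrarily small, for all periods at once. This is a fiberwise form of the Bestvina--Walsh method for improving the controlled connectivity of a map; see \cite{Be} and \cite[\S4]{BFMW}. In Part \ref{part:remove} we remove periodic points from one small region at a time while keeping the null-homotopies for all other periods. The removal uses the Freudenthal theorem as in \cite{KW1}, and a local version of the unwinding of the Fuller map in \cite{MP}. Part \ref{part:apply} compares bounded and unbounded $\TR$ and proves the remaining statements.

\section{The Fuller trace as a fixed point transfer}\label{sec:transfer}

We work in the $\infty$-category of spectra, and a quotient of spaces means a mapping cone. For a $C_N$-space $X$ write $h(X)=\Sigma^\infty_+X_{hC_N}$. The tom Dieck splitting \cite[Ch.~V]{LMS} is a natural equivalence
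\[ (\Sigma^\infty_+X)^{C_N}\simeq\prod_{k\mid N}\Sigma^\infty_+(X^{C_{N/k}})_{hC_k}, \]
and we call $h(X)$ its top factor.

Embed $M$ in $\R^q$, let $r$ be the retraction of a tubular neighborhood, and give $M$ the induced Riemannian metric. Fix $\epsilon_0>0$ with $3\epsilon_0$ less than the convexity radius. Products carry the maximum metric. Nearby maps are joined by the \textbf{straight homotopy} along shortest geodesics.

A \textbf{family} over a compact polyhedron $B$ is a self-map $f$ of $E=B\times M$ over $B$. We write $E^N=B\times M^N$, and regard its points as sequences $(z_i)_{i\in\Z/N}$ in one fiber of $E$. Put
\[
\Fix_N(f)=\{z_{i+1}=f(z_i)\text{ for all }i\},\qquad
P_N^\epsilon(f)=\{\dist(f(z_i),z_{i+1})<\epsilon\text{ for all }i\}.
\]
The points of $P_N^\epsilon(f)$ are \textbf{$\epsilon$-cycles}. We define $\Lambda_N(f)$, $\Lambda^K_N(f)$ and $\TRb^J(f)$ as in the introduction, using total spaces over $B$. Inserting geodesics maps $P^{\epsilon_0}_N(f)$ to $\Lambda_N^K(f)$, for one $K$ independent of $N$.

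Let $U\subseteq E^N$ be an invariant open neighborhood of $\Fix_N(f)$, and let $\tilde U\subseteq B\times\R^{qN}$ be its preimage under $r$. Suppose $\Fix_N(f)$ is empty over a subpolyhedron $A\subseteq B$. Dold's fixed point transfer \cite{Do} is the equivariant map
\[
B/A\wedge S^{qN}\longrightarrow \tilde U/(\tilde U-\Fix_N(f))\longrightarrow U_+\wedge \R^{qN}/(\R^{qN}-0),
\]
given by the Pontryagin--Thom collapse followed by $(b,y)\mapsto (b,ry)\wedge(y_{i+1}-f_b(ry_i))_i$. Here $C_N$ permutes the factors of $\R^{qN}$. Desuspending and projecting to the top factor gives
\[ \theta_N(f)\colon B/A\longrightarrow h(U). \]
This is natural in $U$ and in $(B,A)$, and independent of the embedding up to a contractible choice. The image of the transfer in $\Lambda_N(f)$ is the Fuller trace; see \cite[\S2]{MP} and \cite[\S\S7.7, 9.5]{Ma}. By \cite[Theorems 1.1 and 1.7]{MP}, its other tom Dieck factors are the $\theta_k(f)$ for $k\mid N$. Thus $\theta(f)=(\theta_N(f))_N$, and this lifts to $\TRb^J(f)$.

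Suppose a neighborhood of $\Fix_N(f)$ maps equivariantly to $X$. A \textbf{null-homotopy in $X$} is a null-homotopy of $\theta_N(f)\colon B/A\to h(X)$. It \textbf{comes from} $X'\to X$ if it is homotopic to the image of a null-homotopy in $X'$. If $\Fix_N(f)$ is empty, taking $U=\emptyset$ gives the \textbf{canonical} null-homotopy. Given a homotopy $g_t$, and a map to $X$ from a neighborhood of the fixed set of this homotopy, we get a path $\theta_N(g_t)$ along which null-homotopies are \textbf{transported}.

A contraction of $B$ to a point deforms $\Lambda_N(f)$ into the part over that point: move $b$, and prefix to $\gamma_i$ the path traced out by $f_b(x_i)$. During this deformation $\Lambda_N^K$ stays in $\Lambda_N^{K'}$, for a compact $K'$ independent of $N$. So over a contractible base, the inclusion of a fiber induces an equivalence on $\TRb^J$. Applying $\TRb^J$ to the singular simplices of $\Map(M,M)$ therefore gives a parametrized spectrum, with a section $\theta$. By definition, $\cZ^J(M)\to\Map(M,M)$ is the fibration of paths from $\theta$ to zero. The first assertion of Theorem \ref{thm:main} now reads as follows.

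\begin{quote}
Let $B=[0,1]^d$ with $d\leq m-3$. Let $f$ be $J$-free over $\partial B$, and let $w$ be a null-homotopy of $\theta(f)\colon S^d=B/\partial B\to\TRb^J(f)$. Then some homotopy rel $\partial B$ from $f$ to a $J$-free family transports $w$ to the canonical null-homotopy.
\end{quote}

In Parts \ref{part:squeeze} and \ref{part:remove} the base is this cube, all families are $J$-free over $\partial B$, and all homotopies of families are rel $\partial B$. We handle null-homotopies through the following lemma.

\begin{lem}\label{lem:carrier}
Let $X_0\subseteq X$ be $C_N$-spaces, and let $w$ be a null-homotopy in $X$ of a map $S^j\to h(X_0)$. There is a finite simplicial pair $(V,V_0)$ of dimension at most $j+1$ with a free simplicial $C_N$-action, and an equivariant map $(V,V_0)\to(X,X_0)$, such that $w$ comes from the homotopy pushout $X_0\cup_{V_0}V$. Likewise each class in $\pi_jh(X)$ comes from a finite free complex of dimension at most $j$.
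\end{lem}

\begin{proof}
Let $(\bar X,\bar X_0)$ be the realization of the singular complex of $(X,X_0)\times EC_N$. The inclusion of the union of $\bar X_0$ and the $(j+1)$-skeleton is $(j+1)$-connected, and remains so after applying $h$. So $w$ comes from this union, and by compactness uses only a finite invariant subcomplex $V$ of the skeleton. Put $V_0=V\cap \bar X_0$ and subdivide twice. The last assertion is proved in the same way.
\end{proof}

We call $(V,V_0)\to(X,X_0)$ a \textbf{carrier} of $w$ relative to $X_0$. If $X_0\to X$ factors through $X'$, and the carrier lifts to $X'$ up to equivariant homotopy rel $V_0$, then $w$ comes from $X'$. When $X'\subseteq X$, it is enough to deform the carrier into $X'$ while keeping $V_0$ inside $X'$.

Write $T$ for the generator of $C_N$. An equivariant map $V\to E^N$ has the form $v\mapsto(z(T^iv))_i$, where $z\colon V\to E$ is any map whose $B$-coordinate is $T$-invariant. We specify and deform equivariant maps through this zeroth coordinate.

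\part{Squeezing the null-homotopies}\label{part:squeeze}

In this part we prove that a bounded null-homotopy can be made as small as we like.

\begin{thmx}\label{thm:A}
Let $w$ be a null-homotopy of $\theta(f)$ in $\TRb^J(f)$. For every small $\delta>0$ there is a homotopy from $f$ to a family $g$ such that the transport of $w$ comes from $\prod_{N\in J}h(P_N^\delta(g))$.
\end{thmx}

We push the carriers for all $N$ into one subset of $E$ with one-dimensional fibers. We then deform $f$ along narrow spikes over this subset, so that the carriers nearly consist of orbits. The spikes create new periodic points, and the next section provides the means to account for them.

\section{Spikes}

A compact set $L\subseteq \inter B\times M$ is \textbf{thin} if it is a finite union of compact pieces, each contained in the locus $u=0$ of a chart $(b,s,u)\in\R^d\times\R\times\R^{m-1}$ on $E$ whose first coordinate is the projection to $B$.

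\begin{lem}\label{lem:spike}
For $L$ thin and $\eta>0$, there is a continuous $\chi\colon E\to I$ with $\chi|L=1$ and the following property. Let $V$ be a finite complex of dimension at most $m-2$, and let $(z,c)\colon V\to E\times I$ satisfy $c\leq\chi(z)$. Then there is $z'\colon V\to E$, with the same $B$-coordinate as $z$, such that
\[ \dist(z,z')<\eta,\qquad|\chi(z')-c|<\eta,\qquad z'=z\text{ wherever }c=\chi(z). \]
\end{lem}

\begin{proof}
We induct on the number of pieces, starting from $\chi=0$. Let $\chi$ work for all pieces but the last, with $\eta/4$ in place of $\eta$. In the chart of the last piece choose a compactly supported function $\lambda(b,s)\in I$ that equals $1$ on the piece, and put
\[ \psi(b,s,u)=\max(0,\lambda(b,s)-|u|/\rho). \]
Take $\rho$ so small that the discs $|u|\leq\rho$ over the support of $\lambda$ lie in the chart, have diameter less than $\eta/4$, and are mapped by $\chi$ to sets of diameter less than $\eta/4$. We claim that $\chi'=\max(\chi,\psi)$ works.

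Suppose $c\leq\chi'(z)$. The inductive hypothesis, applied to $(z,\min(c,\chi(z)))$, gives a map $z_1$ that equals $z$ wherever $c\geq\chi(z)$. On the open set $\Omega=\{\psi(z_1)>c\}$ write $z_1=(b,s,u)$ and $\ell=\rho(\lambda(b,s)-c)$, so that $|u|<\ell\leq\rho$. Since $\dim V<m-1$, there is a nowhere zero map $\tilde u\colon\Omega\to\R^{m-1}$ with $|\tilde u-u|<\ell-|u|$. Define
\[ z'=(b,s,\ell\tilde u/|\tilde u|)\text{ on }\Omega,\qquad z'=z_1\text{ elsewhere.} \]
The $u$-coordinate has moved by at most $3(\ell-|u|)=3\rho(\psi(z_1)-c)$, which tends to zero at the frontier of $\Omega$. So $z'$ is continuous. It lies within $\eta/2$ of $z$, and $\psi(z')=\min(\psi(z_1),c)$.

We have $\chi(z')<c+\eta/2$ and $\psi(z')\leq c$. Where $c\leq\chi(z)$ we also have $\chi(z')>c-\eta/2$. Elsewhere $z_1=z$ and $c\leq\psi(z)$, so $\psi(z')=c$. Hence $|\chi'(z')-c|<\eta$. Finally, where $c=\chi'(z)$ we have $z_1=z$ and $\psi(z_1)\leq c$, so $z'=z$.
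\end{proof}

\section{A universal carrier}

\begin{lem}\label{lem:universal}
Let $\cK\subseteq E^{k+1}$ be compact and $\eta>0$. There is a thin set $L$, and a section $\tau\colon L\to E^{k+1}$ of the projection to the first factor with values within $\eta$ of $\cK$, that have the following property for every $N$. Let $V$ be a finite free simplicial $C_N$-complex of dimension at most $d+1$, and let $\alpha\colon V\to\cK$ have invariant $B$-coordinate. Then there is $z'\colon V\to L$, with invariant $B$-coordinate, such that $\dist(\tau z',\alpha)<\eta$.
\end{lem}

\begin{proof}
Take $\eta'\ll\eta$. Choose functions $B\to\inter B$ and $M\to M$ with finite images that move points by less than $\eta'$. Applying them coordinatewise rounds each $p\in E^{k+1}$ to a point $\bar p$. Let $\Delta$ be the finite simplicial complex with vertices $(j,\bar p)$, for $0\leq j\leq d+1$ and $p\in\cK$. A set of vertices spans a simplex when their first entries are distinct and their second entries are pairwise within $3\eta'$. Every simplex is a face of one of dimension $d+1$.

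Assign to each vertex $(j,\bar p)$ a point of $\inter B\times(\R^q)^{k+1}$ within $\eta'$ of $\bar p$. We require its $B$-coordinate to depend only on $j$ and the $B$-coordinate of $\bar p$, and we choose these finitely many points of $B$ in affine general position. Extend affinely and apply $r$. This gives a map
\[ (\beta,x,y)\colon\Delta\to B\times M\times M^k \]
with values within $\eta$ of $\cK$, and $\beta$ has rank $d$ on each $(d+1)$-simplex.

Now vary the points of $\R^q$ that define $x$, independently at each vertex. The pairs $(l,l')\in\Delta\times\Delta$ with $\beta(l)=\beta(l')$ form a polyhedron of dimension at most $d+2<m$. If $l\neq l'$, their barycentric coordinate vectors are linearly independent, so $(x(l),x(l'))$ is a submersion as a function of the vertex positions. By parametric transversality, $(\beta,x)$ is injective for almost every choice. Similarly, let $\xi$ span the kernel of $\beta$ on a $(d+1)$-simplex. The vectors $l$ and $\xi$ are independent, so the vanishing of $\partial_\xi x(l)$ is a condition of codimension $m>d+1$. For almost every choice it never occurs. By the normal form for immersions, the image $L$ of $(\beta,x)$ is then thin. Set $\tau=(\beta,x,y)\circ(\beta,x)^{-1}$.

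Given $V$, subdivide barycentrically until $\alpha$ varies by less than $\eta'$ on each simplex, and then once more. Label each vertex $v$ by the dimension $j(v)$ of the simplex of which it is the barycenter. Then $v\mapsto(j(v),\overline{\alpha(v)})$ is a simplicial map $V\to\Delta$. Let $z'$ be its composite with $(\beta,x)$. Both $j$ and the rounded $B$-coordinate are $T$-invariant, so the $B$-coordinate of $z'$ is invariant. The estimate holds because $\eta'\ll\eta$.
\end{proof}

\section{Tracks and corridors}

Fix $k\geq1$. A \textbf{track} for $f$ with source $z$ is a point $(z,y_1,\dots,y_k)\in E^{k+1}$ such that consecutive terms of $f(z),y_1,\dots,y_k$ are less than $\epsilon_0$ apart. We regard it as a broken geodesic $\gamma$ starting at $f(z)$, with $\gamma(j/k)=y_j$. Its \textbf{truncation} $\gamma^c$ is the track with vertices $\gamma(\min(j/k,c))$. A \textbf{corridor} is a compact set of tracks that is closed under truncation and is a neighborhood of the constant tracks.

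For a set $\cO$ of tracks, let $Y_N(\cO)$ be the space of cyclic sequences of $N$ tracks in $\cO$, each ending at the source of the next. If $\cO$ is a neighborhood of the constant tracks and $\rho$ is small, we embed $P_N^\rho(f)$ in $Y_N(\cO)$ by taking the constant track at $z_i$ and moving its last vertex to $z_{i+1}$.

A \textbf{deformation of $f$ in} an open set $\cO$ is a homotopy $\gamma_t$ of sections of the source map $\cO\to E$, consisting of constant tracks for $t=0$ and over $\partial B$. The endpoints form a homotopy $g_t$ of $f$. Moving the last vertex of $\gamma_t(z_i)$ to $z_{i+1}$ maps $P_N^\rho(g_t)$ to $Y_N(\cO)$ for small $\rho$. So null-homotopies in $Y_N(\cO)$ can be transported from $f$ to $g_1$.

\begin{prop}\label{prop:squeeze}
Let $\cK$ be a corridor and $\cO\supseteq\cK$ an open set of tracks. For each $N\in J$ let $w_N$ be a null-homotopy of $\theta_N(f)$ in $Y_N(\cK)$. For every small $\delta>0$ there is a deformation of $f$ in $\cO$ such that, for all $N\in J$, the transport of $w_N$ in $Y_N(\cO)$ comes from $P_N^\delta(g_1)$.
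\end{prop}

\begin{proof}
Take $\delta$ so small that all points within $2\delta$ of $\cK$ lie in $\cO$. Take $\eta$ much smaller, depending only on $f$, $\cK$ and $\delta$, and let $L$ and $\tau$ be given by Lemma \ref{lem:universal}. Extend $\tau$ to a small neighborhood of $L$, and truncate it there by a cutoff function that equals $1$ on $L$. We obtain a track $\tau(z)$ for every $z\in E$, constant over $\partial B$, all of whose truncations lie within $\delta$ of $\cK$. Let $H(z,c)$ be the endpoint of $\tau(z)^c$.

For $\cA\subseteq E\times I$, let $X_N^\epsilon(\cA)$ be the space of cyclic sequences of $N$ points $(z_i,c_i)\in\cA$, over one point of $B$, with
\[ \dist(H(z_i,c_i),z_{i+1})<\epsilon . \]
For $\epsilon\leq\delta$ this maps to $Y_N(\cO)$, by moving the last vertex of $\tau(z_i)^{c_i}$ to $z_{i+1}$. Note that $X^\epsilon_N(E\times0)=P^\epsilon_N(f)$.

We first show that $w_N$ comes from $X_N^{\delta/2}(\cA_0)$, where $\cA_0=E\times0\cup L\times I$. Take a carrier $(V,V_0)$ in $Y_N(\cK)$ relative to $P_N^\eta(f)$. Let $\alpha\colon V\to\cK$ be its zeroth track, with source $z$, and let $z'$ be given by Lemma \ref{lem:universal}. The endpoint of $\tau z'(v)$ is within $2\eta$ of $z'(Tv)$, so $(z',1)$ defines an equivariant map $V\to X_N^{\delta/2}(\cA_0)$. For $v\in V_0$, the whole track $\tau z'(v)$ and the point $z'(Tv)$ are close to $f(z(v))$, with an error that tends to zero with $\eta$. We can therefore extend the map over a collar attached to $V_0$, first lowering $c$ from $1$ to $0$ and then moving $z'$ straight back to $z$. The extension agrees with the carrier on the end of the collar. Its image in $Y_N(\cO)$ is within $\delta$ of the carrier, extended constantly along the collar. The straight homotopy between the two stays in $Y_N(\cO)$, which proves the claim.

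Next apply Lemma \ref{lem:spike} to $L$, with a tolerance $\eta'$ so small that $\eta'$ plus the variation of $H$ over distance $\eta'$ is less than $\delta/2$. Put
\[ \gamma_t(z)=\tau(z)^{t\chi(z)},\qquad \cA=\{(z,c)\mid c\leq\chi(z)\}\supseteq\cA_0 . \]
Setting $c_i=t\chi(z_i)$ embeds $P_N^{\delta/2}(g_t)$ in $X_N^{\delta/2}(\cA)$. Hence the transport of $w_N$ comes from $X_N^{\delta/2}(\cA)$. Take a carrier there relative to $P_N^{\delta/2}(g_1)$, with zeroth coordinate $(z,c)$. It has dimension at most $d+1\leq m-2$, so Lemma \ref{lem:spike} supplies a map $z'$. The straight homotopy from $(z,c)$ to $(z',\chi(z'))$ preserves the $B$-coordinate and is stationary on $V_0$. It deforms the carrier, inside $X_N^\delta(E\times I)$, into $P_N^\delta(g_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The null-homotopy $w$ comes from $\prod_Nh(\Lambda_N^K(f))$ for some compact $K$. The paths in $K$ are equicontinuous. So for large $k$ they deform, with fixed endpoints and through a compact set of paths, to broken geodesics with $k$ segments of length at most $\epsilon_0/2$. We may thus assume that $w_N$ lies in $Y_N(\cK)$, where $\cK$ is the corridor of all such tracks. Apply Proposition \ref{prop:squeeze} with $\cO$ the set of all tracks.

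Each $Y_N(\cO)$ maps to $\Lambda_N^{K'}(f)$, for one compact $K'$. The family $\gamma_t$ gives a homotopy with fixed endpoints between the path $\gamma_t(z)$ and the path $s\mapsto g_{st}(z)$, again through a compact set. So transport in $Y_N(\cO)$ agrees with transport in $\TRb^J$.
\end{proof}

\part{Removing the periodic points}\label{part:remove}

In this part we prove that small null-homotopies are realized by homotopies to $J$-free families. Together with Theorem \ref{thm:A}, this gives the first assertion of Theorem \ref{thm:main}.

\begin{thmx}\label{thm:B}
For each $N\in J$, let $w_N$ be a null-homotopy of $\theta_N(g_0)$ in $P_N^{\delta}(g_0)$, where $\delta\leq\epsilon_0/100$. Then there is a homotopy from $g_0$ to a $J$-free family that transports $(w_N)$, in $\TRb^J$, to the canonical null-homotopy.
\end{thmx}

The proof is an infinite sequence of perturbations. The difficulty is that after removing some $n$-periodic points, we must shrink the remaining null-homotopies without bringing those points back. Section \ref{sec:local} does the removal, and Section \ref{sec:avoid} finds a corridor in which it is safe to squeeze.

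\section{Null families and towers}

Let $\cB$ be the space of families $g$ that agree with $g_0$ over $\partial B$ and satisfy $\dist(g,g_0)<\epsilon_0/2$. Put $\cU_N=P_N^{\epsilon_0}(g_0)$. This contains $\Fix_N(g)$ for every $g\in\cB$, and $\cB$ is contractible. So $w_N$ determines a homotopy class $w_N(g)$ of null-homotopies of $\theta_N(g)$ in $\cU_N$, compatibly with transport. All perturbations below are tacitly small enough to stay in $\cB$, and all cycles considered lie in $\cU_N$.

Call $g$ \textbf{$\epsilon$-null} if $w_N(g)$ comes from $P_N^\epsilon(g)$ for every $N\in J$. Call it \textbf{null} if it is $\epsilon$-null for all small $\epsilon>0$. From now on tracks have $k=1$. A set of tracks $\cO$ is then a relation on each fiber of $E$, and $Y_N(\cO)\subseteq E^N$ is its set of $N$-cycles.

\begin{lem}\label{lem:null}
Suppose $g$ is $\epsilon$-null.
\begin{enumerate}
\item If $\dist(g,g')\leq\eta$, then $g'$ is $(\epsilon+\eta)$-null. In particular, a uniform limit of null families is null.
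\item There is a null family within $4\epsilon$ of $g$.
\end{enumerate}
\end{lem}

\begin{proof}
Along the straight homotopy $g_t$ from $g$ to $g'$ we have $P_N^\epsilon(g_t)\subseteq P_N^{\epsilon+\eta}(g')$. This proves (1). For (2), apply Proposition \ref{prop:squeeze} with $\cK$ the tracks of length at most $\epsilon$ and $\cO$ those of length less than $2\epsilon$. We get an $\epsilon/2$-null family within $2\epsilon$ of $g$. Iterate and pass to the limit, which is null by (1).
\end{proof}

An \textbf{$n$-tower} for $g$ over a compact set $R\subseteq E$ consists of a compact set $R'$, and of compact sets $A_j$ inside open sets $O_j$ for $0\leq j\leq n$, with these properties.
\begin{itemize}
\item $R\subseteq\inter R'$, $R'\subseteq\inter A_0$, $\overline{O_0}\subseteq A_n$, and $g(\overline{O_j})\subseteq\inter A_{j+1}$ for $j<n$.
\item The sets $O_1,\dots,O_n$ are pairwise disjoint and have diameter less than $\epsilon_0$.
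\item $\overline{O_j}\subseteq\inter B\times M_j$ for a coordinate chart $M_j\cong\R^m$ of $M$, with $M_0=M_n$, and $A_j$ is a cube in these coordinates.
\end{itemize}
If $z$ lies over $\inter B$ and has least period $n$, then some neighborhood of $z$ has an $n$-tower: choose $O_n,A_n,O_{n-1},\dots$ in this order, as small neighborhoods of the points $g^j(z)$. A tower for $g$ is also a tower for all nearby families.

\section{Local removal}\label{sec:local}

We need a form of the Freudenthal theorem in which a map must avoid finitely many moving points.

\begin{lem}\label{lem:wedge}
Let $p\colon Q\to X$ be a finite-to-one PL map of compact polyhedra with $\dim X\leq2m-3$. Let $D\subseteq\R^m$ be a cube centered at $0$, and let $\sigma\colon Q\to D$ be PL and injective on each fiber of $p$. Put $Q_1=\sigma^{-1}(\partial D)$. Then every stable null-homotopy of
\[ \sigma\colon Q/Q_1\to\R^m/(\R^m-0)\simeq S^m \]
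is homotopic to $t\mapsto\sigma-t\phi p$, for some $\phi\colon X\to\inter D$ such that $\sigma-\phi p$ is nowhere zero.
\end{lem}

\begin{proof}
A map $u\colon Q\to\partial D$ extending $\sigma|Q_1$ gives a null-homotopy, namely the linear homotopy from $\sigma$ to $u$. Over each point of $Q$ this construction is the stabilization $S^{m-1}\to\Omega^\infty\Sigma^\infty S^{m-1}$, which is $(2m-3)$-connected. As $\dim Q\leq2m-3$, every stable null-homotopy arises from some $u$.

For $\phi$ as in the statement, let $u_\phi(y)$ be the point where the ray from $\phi p(y)$ through $\sigma(y)$ meets $\partial D$. It equals $\sigma(y)$ on $Q_1$. The maps $u_\phi-t\phi p$ are nowhere zero, agree with $\sigma-t\phi p$ on $Q_1$, and end at a positive multiple of $\sigma-\phi p$. By convexity of $\R^m$, the null-homotopies defined by $u_\phi$ and by $\phi$ are therefore homotopic. It remains to find $\phi$ with $u_\phi\simeq u$ rel $Q_1$.

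Triangulate so that $p$ is simplicial and $Q_1$ is a subcomplex, and induct over the simplices $e$ of $X$. Suppose $\phi$ is defined on $\partial e$ and, after a homotopy of $u$, that $u_\phi=u$ over $\partial e$. Extend $\phi$ to a small collar of $\partial e$ in $e$. It still avoids $\sigma$ there, and after a further small homotopy $u_\phi=u$ over the collar.

Let $e'$ be the complementary disc. Then $p^{-1}(e')$ is a finite union of copies of $e'$, each contained in $Q_1$ or disjoint from it. Say $l$ of them are disjoint from it. The allowed values of $\phi$ form a bundle over $e'$ whose fiber is $\inter D$ with $l$ points deleted. The ray construction maps this fiber to $(\partial D)^l$. A small sphere around the $i$th point has degree $\pm1$ on the $i$th factor and degree zero on the others. So this map is equivalent to the inclusion $\bigvee^lS^{m-1}\to\prod^lS^{m-1}$, which is $(2m-3)$-connected. Since $\dim e'\leq2m-3$, we can extend $\phi$ over $e'$ with $u_\phi\simeq u$ rel boundary. Extend the homotopy of $u$ over $Q$, rel $Q_1$, and continue.
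\end{proof}

\begin{prop}[Step 1 of Theorem \ref{thm:B}]\label{prop:local}
Let $g\in\cB$ be null, with an $n$-tower over $R$, where $n\in J$. For every small $\epsilon>0$ there is an $\epsilon$-null family $f$ within $\epsilon$ of $g$ such that
\begin{enumerate}
\item[(a)] $F=f^{n-1}\colon A_1\to A_n$ is PL and finite-to-one,
\item[(b)] $f^n$ has no fixed points in $A_0$, and
\item[(c)] $w_n(f)$ comes from the space of $\epsilon$-cycles of $f$ with no term in $R'$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\epsilon\gg\epsilon_1\gg\kappa\gg\epsilon_2$ in this order. The smallness required of each depends only on the earlier ones, the tower, and the modulus of continuity of $g$. Take $f_0$ within $\epsilon_2$ of $g$ that is PL and finite-to-one on $A_0,\dots,A_{n-1}$; a simplexwise affine approximation over $B$ with generic vertex values will do. Then $f_0$ is $2\epsilon_2$-null. Put $F=f_0^{n-1}|A_1$.

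Differences of points in a fiber are taken in the charts, with the maximum norm. Let $D=[-\kappa,\kappa]^m$, and define
\begin{align*}
\sigma(y)&=y-f_0(F(y)),\\
Q&=\{y\in A_1\mid F(y)\in A_0,\ |\sigma(y)|\leq\kappa\},\qquad Q_1=\{y\in Q\mid |\sigma(y)|=\kappa\},\\
G&=\{y\in\inter A_1\mid F(y)\in O_0,\ |\sigma(y)|<\kappa\}.
\end{align*}
Then $Q\subseteq\inter A_1$, and $G\cap Q=Q-Q_1$ is closed in $G$. The maps $F\colon Q\to A_0$ and $\sigma\colon Q\to D$ satisfy the hypotheses of Lemma \ref{lem:wedge}, because $\dim A_0=d+m\leq2m-3$.

Let $\hat G\subseteq E^n$ consist of the sequences with $z_1\in G$ for which $e_j=z_{j+1}-f_0(z_j)$ lies in $\inter D$ for $1\leq j<n$. The coordinates $(z_1,e)$ identify this open set with $G\times(\inter D)^{n-1}$. On it $z_j\in A_j$ for $1\leq j\leq n$, so its $C_n$-translates are disjoint. Also $\hat G\subseteq P_n^{\epsilon_1}(f_0)$. Put
\[
Z=\{z_1\in A_1,\ F(z_1)\in A_0\}\subseteq E^n,\qquad U'=P_n^{\epsilon_1}(f_0)-C_nZ,\qquad U=U'\cup C_n\hat G .
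\]
No cycle in $U'$ has a term in $R'$. Indeed, if $z_0\in R'$ then $z_1\in A_1$, and $F(z_1)$ is close to $z_n=z_0$, hence in $A_0$. Similarly $P_n^{2\epsilon_2}(f_0)\cap Z\subseteq\hat G$, so $P_n^{2\epsilon_2}(f_0)\subseteq U$. Lift $w_n(f_0)$ to a null-homotopy $w$ in $U$.

Given $\phi\colon A_0\to\inter D$, extend it to a compactly supported map $O_0\to\inter D$ and put $f_t=f_0+t\phi$. This does not change $F$. We have $\Fix_n(f_t)\subseteq U$, and the points of $\Fix_n(f_t)\cap Z$ correspond to the zeros of $\sigma-t\phi F$ on $Q$. By excision $U/U'\simeq (C_n)_+\wedge\hat G/(\hat G-Z)$. Together with Alexander duality for the pair $(Q,Q_1)$ in $\R^{d+m}$ \cite[\S3]{DP}, this gives
\begin{equation}\label{eq:dual}
h(U)/h(U')\simeq\Sigma^\infty\hat G/(\hat G-Z)\simeq\Sigma^\infty G/(G-Q)\simeq\map(Q/Q_1,\Sigma^\infty S^{d+m}).
\end{equation}
We claim that \eqref{eq:dual} takes $\theta_n(f_t)$ to the stable map $\sigma-t\phi F\colon Q/Q_1\to S^m$.

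Since $U/U'$ is induced from the trivial group, its fixed point spectrum has only the top tom Dieck factor. The Wirthm\"uller isomorphism identifies this factor by forgetting the action and projecting to one wedge summand. So the image of $\theta_n(f_t)$ is the nonequivariant transfer. In the charts, this is the collapse onto $\hat G$ combined with the map
\[ (z_1,e)\longmapsto\big(z_1-f_t(z_n(z_1,e)),\ e\big). \]
The coordinates $(z_1,e)$ differ from $(z_1,\dots,z_n)$ by a shear, which is isotopic to the identity and so does not affect the collapse. Replacing $z_n(z_1,e)$ by $z_n(z_1,se)$ and letting $s$ go to $0$ leaves the zero set unchanged. We arrive at the suspension of $\sigma-t\phi F$ by the $e$-coordinates. Finally, Alexander duality is given by the collapse followed by the diagonal, so it takes the transfer defined by a map to $\R^m$ to that map. This proves the claim. The identification is natural in $t$, and it preserves the canonical null-homotopy when there are no zeros on $Q$.

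The image of $w$ is thus a stable null-homotopy of $\sigma$. Choose $\phi$ realizing it, by Lemma \ref{lem:wedge}, and let $f=f_1$. Then $\Fix_n(f)\subseteq U'$, which gives (b). The transport of $w$ to $f$ has the same image in $h(U)/h(U')$ as the canonical null-homotopy. By the fiber sequence $h(U')\to h(U)\to h(U)/h(U')$, it comes from $U'$. This gives (c). The remaining claims follow from $\dist(f,f_0)<\epsilon_1$ and Lemma \ref{lem:null}(1).
\end{proof}

\section{A corridor with no short cycles through a region}\label{sec:avoid}

\begin{prop}[Step 2 of Theorem \ref{thm:B}]\label{prop:avoid}
Let $g\in\cB$ be null, with an $n$-tower over $R$, where $n\in J$. Suppose $g^N$ has no fixed points for $N\in J$ with $N<n$. For every small $\epsilon>0$ there is a family $f$ within $\epsilon$ of $g$, and a corridor $\cK$ for $f$ of tracks of length at most $\epsilon$, such that
\begin{enumerate}
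\item $w_N(f)$ comes from $Y_N(\cK)$ for every $N\in J$, and
\item no cycle in $Y_n(\cK)$ has a term in $R$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $f$ from Proposition \ref{prop:local}, applied with a number $\epsilon_1\ll\epsilon$. For $N<n$ the space $P_N^{\epsilon_1}(f)$ is empty, so $w_N(f)$ is canonical and (1) is automatic. For $N\geq n$ lift $w_N(f)$ to $P_N^{\epsilon_1}(f)$, or for $N=n$ to the subspace in (c). Take a carrier relative to $P^\rho_N(f)$, with zeroth coordinate $z\colon V\to E$. The small number $\rho$ will be chosen last. We call $(z(v),z(Tv))$ a \emph{step} of the carrier and $\dist(f(z(v)),z(Tv))$ its \emph{error}. We will deform $z$ through $\epsilon/2$-cycles until all steps lie in a compact set that does not depend on $N$, $\rho$ or the carrier.

\smallskip
\emph{The set to be avoided.} By (a), there are finitely many compact sets $X_a\subseteq R$ and continuous maps $q_a\colon X_a\to A_1$ whose values at each $z\in R$ are exactly the points of $F^{-1}(z)$. By (b), the vector $\omega_a(z)=\exp_{f(z)}^{-1}q_a(z)$ is nonzero. Extend $\omega_a$ to a nowhere zero vector field along $f$ on a compact neighborhood $X_a^+\subseteq\inter A_0$ of $X_a$. Let $\nu>0$ be a lower bound for all $|\omega_a|$. The set
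\[ Z_a=\{(z,\exp_{f(z)}t\omega_a(z))\mid z\in X_a,\ t\geq1,\ |t\omega_a(z)|\leq\epsilon_0\} \]
is compact and disjoint from the graph of $f$. If a track with source $z\in R$ misses every $Z_a$, then none of its truncations ends in $F^{-1}(z)$.

\smallskip
\emph{Unwinding.} Choose cutoff functions $\lambda_j$ supported in $O_j$ and equal to $1$ on $A_j$. For $j=1,\dots,n-1$ in turn, move each $z(Tv)$ toward $f(z(v))$ by the fraction $\lambda_j(z(v))$ of the distance. The $j$th move affects only points of $A_{j+1}$, and leaves them in $A_{j+1}$. As the sets $O_1,\dots,O_n$ are disjoint, it does not disturb what the earlier moves achieved. In the end
\begin{equation}\label{eq:exact}
z(Tv)=f(z(v))\quad\text{whenever }z(v)\in A_1\cup\dots\cup A_{n-1}.
\end{equation}
By uniform continuity of $g$, the displacements and errors tend to zero with $\epsilon_1$, uniformly in $N$. In particular the errors stay below $\epsilon/4$. On $V_0$ they tend to zero with $\rho$. For $N=n$ the map $z$ began outside $R'$, so it now stays a definite distance from $R$. Its steps therefore stay a definite distance from every $Z_a$. For the next two paragraphs assume $N>n$.

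\smallskip
\emph{Colors.} The complex $V$ is a union of $(2n+1)(d+2)$ closed sets $W$, which we call colors, each satisfying $W\cap T^jW=\emptyset$ for $1\leq j\leq n$. This is a standard coloring argument; compare \cite{vD}. For fixed $i$, the open stars of the barycenters of the $i$-simplices are disjoint in the barycentric subdivision. The elements $T,\dots,T^n$ fix no simplex, so joining each $i$-simplex to its images under $T^{\pm1},\dots,T^{\pm n}$ gives a loopless graph of degree at most $2n$. Color this graph with $2n+1$ colors, and take the union of the stars of each color. Do this for $0\leq i\leq d+1$, and shrink the resulting open cover to a closed one.

\smallskip
\emph{Pushing off.} Fix an index $a$, a color $W$, and a small number $0<\mu\leq\nu/6$. Put $\xi(v)=\exp^{-1}_{f(z(v))}z(Tv)$ and
\[ W'=\{v\in W\mid z(v)\in X_a^+,\ |\xi(v)|\geq\nu/2\}. \]
For small $\rho$ this set misses $V_0$. Over $W'$, the component of $\xi$ orthogonal to $\omega_a$ is a section of a vector bundle of rank $m-1>\dim V$. Perturb it by less than $\mu$ to be nowhere zero, and then lengthen it to length $\mu$ wherever it is shorter. We obtain a field $\zeta$ on $W'$ with $|\zeta|\leq2\mu$, such that $\xi+\zeta$ is at distance at least $\mu$ from the line spanned by $\omega_a$.

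Extend $\zeta$ to $V$ with the same bound and with support in a neighborhood $W''$ of $W'$. Take $W''$ so small that it misses $V_0$, that $z(W'')\subseteq A_0$, and that $(W\cup W'')\cap T^jW''=\emptyset$ for $1\leq j\leq n$. For $v\in W''$ and $1\leq j\leq n$, replace
\[ z(T^jv)\qquad\text{by}\qquad f^{j-1}\big(\exp_{f(z(v))}(\xi(v)+\zeta(v))\big). \]
By \eqref{eq:exact} this changes nothing where $\zeta=0$, so scaling $\zeta$ gives a homotopy rel $V_0$. The points $z(T^jv)$ lie in $\inter A_j$ throughout, and $z(v)\in A_0\subseteq A_n$, so \eqref{eq:exact} is preserved. The size of the homotopy tends to zero with $\mu$, uniformly in $N$.

For $v\in W$ the point $z(v)$ has not moved. If it lies in $X_a^+$, the new vector $\xi(v)$ is at distance at least $\mu$ from the ray $\{t\omega_a\mid t\geq1\}$. This holds on $W'$ by construction, and off $W'$ because the new vector has length at most $\nu/2+2\mu\leq\nu-\mu$. Hence the steps at points of $W$ are now bounded away from $Z_a$, by an amount that depends on $\mu$ but not on $N$ or the carrier.

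Repeat this for each pair $(a,W)$. The number of pairs does not depend on $N$. We may therefore choose the numbers $\mu$ successively and independently of $N$, so small that all errors stay below $\epsilon/2$ and the later moves use up at most half of each earlier margin.

\smallskip
\emph{The corridor.} There is now $\mu_*>0$ such that the steps of all our carriers, for $N\geq n$, lie in the compact set $\Sigma$ of tracks $(z,y)$ with the following properties: the length is at most $\epsilon/2$, the distance to each $Z_a$ is at least $\mu_*$, and $y=f(z)$ if $z\in\inter A_j$ for some $1\leq j<n$. Let $\Sigma^*$ consist of the truncations of these tracks and the constant tracks.

Suppose a cycle in $Y_n(\Sigma^*)$ had $z_0\in R$. Then $z_1\in\inter A_1$, and the next $n-1$ steps follow $f$ exactly. So $F(z_1)=z_0$, contrary to the choice of the $Z_a$. By compactness, no such cycle exists for a small compact neighborhood of $\Sigma^*$ either. Let $\cK$ consist of the tracks all of whose truncations lie in this neighborhood. It is a corridor containing $\Sigma$, and it satisfies (2). Finally, choose $\rho$ so small that the deformations keep $V_0$ inside $Y_N(\cK)$. Then (1) follows.
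\end{proof}

\begin{cor}[Step 3 of Theorem \ref{thm:B}]\label{cor:dense}
Under the hypotheses of Proposition \ref{prop:avoid}, there are null families arbitrarily close to $g$ whose $n$th iterates have no fixed points in $R$.
\end{cor}

\begin{proof}
Take $f$ and $\cK$ from Proposition \ref{prop:avoid}. By compactness there are open sets $\cK\subseteq\cO\subseteq\overline{\cO}\subseteq\cO'$ of tracks of length less than $2\epsilon$ such that no cycle in $Y_n(\cO')$ has a term in $R$. For any small $\delta'$, Proposition \ref{prop:squeeze} gives a $\delta'$-null family with graph in $\cO$. By Lemma \ref{lem:null}(2) there is a null family within $4\delta'$ of it, and for small $\delta'$ its graph lies in $\cO'$. This family is within $3\epsilon$ of $g$ and has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lem:null}(2) there is a null family within $4\delta$ of $g_0$. We treat the elements $n\in J$ in increasing order. Suppose $g$ is null and $g^N$ has no fixed points for $N\in J$ with $N<n$. Since $J$ is closed under divisors, every fixed point of $g^n$ has least period $n$. It also lies over $\inter B$. Cover these points by the interiors of finitely many compact sets $R_i$ that have $n$-towers.

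Every family in some neighborhood of $g$ has the same towers, has no periodic points of the earlier periods, and has all its $n$-periodic points in $\bigcup R_i$. Having no $n$-periodic points in a compact set is an open condition. So we may apply Corollary \ref{cor:dense} to the $R_i$ in turn, and obtain a null family arbitrarily close to $g$ with no $n$-periodic points. Choose a closed ball about it in $\cB$, of radius at most $2^{-n}$, consisting of families with no $n$-periodic points. Make all later perturbations in the interior of this ball.

The resulting sequence of families terminates or converges. Its limit $g_\infty$ is $J$-free, and is null by Lemma \ref{lem:null}(1). For each $N\in J$ the space $P_N^\epsilon(g_\infty)$ is empty for small $\epsilon$, so $w_N(g_\infty)$ is the canonical null-homotopy in $\cU_N$. All the spaces $\cU_N$ map to $\Lambda_N^K(g_0)$ for one compact $K$. Transport in $\cU_N$ along the straight homotopy from $g_0$ to $g_\infty$ agrees with transport in $\TRb^J$, since all the paths involved lie in convex balls. This homotopy therefore has the required property.
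\end{proof}

\part{Bounded and unbounded traces}\label{part:apply}

\section{Finite fundamental groups}

\begin{thmx}\label{thm:C}
If $\pi_1M$ is finite or $J$ is finite, then $\TRb^J(M;f)\to\TR^J(M;f)$ is an equivalence.
\end{thmx}

The proof rests on a relative form of an observation of Gromov \cite{Gr} about lengths of paths.

\begin{lem}\label{lem:paths}
Suppose $\pi_1M$ is finite. For every compact $K\subseteq M^I$ and every $j$, there is a compact $K'\supseteq K$ with the following property. Every map $(V,V_0)\to(M^I,K)$ from a finite simplicial pair of dimension at most $j$ deforms into $K'$, rel $V_0$ and keeping the endpoints of all paths fixed.
\end{lem}

\begin{proof}
The space $\Omega M$ has finitely many components, each a simple space with finitely generated homotopy groups. So it is homotopy equivalent to a CW complex $Y$ with finite skeleta \cite{Wa}. Let $\varphi\colon\Omega M\to Y$ and $\psi\colon Y\to\Omega M$ be inverse equivalences. Given a compact $K_0\subseteq\Omega M$, let $K_1$ be the union of two compact sets: the trace of $K_0$ under a homotopy from the identity to $\psi\varphi$, and the image under $\psi$ of a finite subcomplex containing $\varphi(K_0)$ and the $j$-skeleton. By cellular approximation, every map $(D^i,\partial D^i)\to(\Omega M,K_0)$ with $i\leq j$ deforms rel boundary into $K_1$.

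The endpoint map $M^I\to M\times M$ is a fiber bundle with fiber $\Omega M$. It is trivialized locally by applying to $\gamma(t)$ isotopies of $M$ that move the two endpoints. Fix finitely many compact trivializing sets whose interiors cover $M\times M$, and subdivide $V$ so that each simplex lies over one of them. Now induct over the skeleta of $V$, using the previous paragraph in each trivialization. The compact set is enlarged $j+1$ times, in a way that does not depend on $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $J$ is finite, the product commutes with the filtered colimit. Suppose $\pi_1M$ is finite. By Lemma \ref{lem:carrier}, each coordinate of a class in $\pi_j\TR^J(M;f)$ comes from an equivariant map $V\to\Lambda_N(f)$ with $\dim V\leq j$. Apply Lemma \ref{lem:paths} to the zeroth path $\gamma_0\colon V\to M^I$, and put $\gamma_i=\gamma_0T^i$. This deforms the map equivariantly into $\Lambda_N^{K'}(f)$, with $K'$ independent of $N$. So the comparison map is surjective on $\pi_j$. For injectivity, apply the same argument to carriers, relative to $\Lambda_N^K(f)$, of null-homotopies in $\Lambda_N(f)$.
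\end{proof}

\section{Bundles, spheres and tori}

\begin{proof}[Proof of Theorem \ref{thm:bundles} and Corollary \ref{cor:finite}]
The constructions of Section \ref{sec:transfer} apply to a bundle, using a fiberwise embedding over each compact subcomplex of $B$. The trace of a $J$-free family vanishes, and the trace is invariant under fiberwise homotopy. Conversely, $f$ and a null-homotopy of its trace form a section of a fibration over $B$ with fiber $\cZ^J(M)$. The $J$-free families are the sections of a bundle with fiber $\Free^J(M)$ that maps to this fibration. The map is $(m-3)$-connected on fibers and $\dim B\leq m-3$, so the section lifts up to homotopy.

In the corollary, (1) clearly implies (2). If (2) holds, then each fiberwise $\theta_N(f)$ vanishes. Since $\TR$ is a product, this is (3). Finally, (3) implies (1) by Theorem \ref{thm:C} and Theorem \ref{thm:bundles}.
\end{proof}

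\begin{proof}[Proof of Corollary \ref{cor:spheres}]
The space $\Free^{\{1\}}(S^m)$ is contractible, being the space of sections of a bundle with fibers $S^m-\{x\}$. By Theorem \ref{thm:main}, the space $\cZ^{\{1\}}(S^m)$ is $(m-3)$-connected. Let $f$ be aperiodic, for example an irrational rotation. By Theorem \ref{thm:C}, the fiber of $\cZ^{\mathbb N}(S^m)\to\cZ^{\{1\}}(S^m)$ through $f$ is
\[ \Omega^{\infty+1}\prod_{N\geq2}h(\Lambda_N(f)). \]
For $i\leq m-4$, this fiber has the same $\pi_i$ as $\cZ^{\mathbb N}(S^m)$, and hence as $\Aper(S^m)$. Each $\Lambda_N(f)$ is $(m-2)$-connected, since it fibers over $(S^m)^N$ with fiber $(\Omega S^m)^N$. So $h(\Lambda_N(f))\to\Sigma^\infty_+BC_N$ is an isomorphism on $\pi_{i+1}$. The last statement follows from $\pi_1^s((BC_N)_+)\cong\Z/2\oplus\Z/N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $f$ be a translation of $\T^m=\R^m/\Z^m$ of infinite order, and let $\Phi$ be the homotopy fiber of $\Free^J(\T^m)\to\Map(\T^m,\T^m)$ over $f$. If the map of Theorem \ref{thm:main} were $(m-2)$-connected, then so would be the map of fibers $\Phi\to\Omega^{\infty+1}\TRb^J(\T^m;f)$. As $h(\Lambda_1(f))$ is a factor of $\TRb^J$, every map $S^{m-2}\to\Omega^{\infty+1}h(\Lambda_1(f))$ would then lift to $\Phi$ up to homotopy.

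We have $\Lambda_1(f)\simeq\Z^m\times\T^m$. By duality, homotopy classes of such maps form the group
\[ \bigoplus_{a\in\Z^m}\pi_s^{m-1}(S^{m-2}\times\T^m) \]
of stable cohomotopy classes. A map $S^{m-2}\to\Phi$ gives a family without fixed points together with a homotopy to $f$. Lifting its displacement to the universal cover gives a map
\[ u\colon S^{m-2}\times\T^m\to\R^m-\Z^m. \]
As in \eqref{eq:dual}, the $a$th coordinate of its class is represented, up to sign, by $u-a\colon S^{m-2}\times\T^m\to\R^m-0$. Let $u_a\in H^{m-1}(S^{m-2}\times\T^m)$ be the corresponding cohomology class. Since $\R^m-\Z^m$ is homotopy equivalent to a wedge of $(m-1)$-spheres, $u_au_{a'}=0$ for all $a$ and $a'$.

On the other hand, $S^{m-2}\times\T^m$ splits stably as a wedge of spheres, so every cohomology class comes from stable cohomotopy. Let $\iota$ generate $H^{m-2}(S^{m-2})$ and let $x_1,\dots,x_m$ be a basis of $H^1(\T^m)$. The classes $x_1\cdots x_{m-1}$ and $\iota x_m$ have nonzero product. An element of the direct sum with these as two of its coordinates does not lift to $\Phi$. This proves the first claim.

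For the second, the components of $\Lambda_N(f)$ are indexed by the total displacement of the paths $\gamma_i$, which ranges over a coset of $\Z^m$ and is $C_N$-invariant. The subspace $\Lambda_N^K(f)$ meets only components whose displacement has norm at most $cN$, where $c$ depends on $K$. For each $N\in J$, choose a nonzero class in $\pi_1h(\Lambda_N(f))$ supported on a component with displacement of norm at least $N^2$; the Hopf class on a point will do. If $J$ is infinite, the resulting element of $\pi_1\TR^J$ is not in the image of $\pi_1\TRb^J$, and so it does not come from $\pi_0\Phi$.
\end{proof}

\end{document}
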